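\documentclass{amsart}
\usepackage{amssymb,amsmath,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lm}[thm]{Lemma}
\theoremstyle{remark}
\newtheorem{exam}[thm]{Example}
\numberwithin{equation}{section}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bv}{\mathbf{v}}
\newcommand{\by}{\mathbf{y}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\bA}{\mathbf{A}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\diag}{diag}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\title[The Lebesgue decomposition of Brown measures]{The Lebesgue decomposition of Brown measures of polynomials in free semicircular operators}
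\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\begin{abstract}
We determine the Lebesgue decomposition of the Brown measure of every polynomial in free semicircular operators. The absolutely continuous part has a semialgebraic density. A singular part occurs only for polynomials $p(Q)$, where $Q$ is self-adjoint for a possibly indefinite polynomial metric $h$, and it is then given by the variation of the signature of $h(Q-t)$. This characterizes the polynomials whose spectrum has zero area, and gives the limiting law of the real eigenvalues of the corresponding GUE models. We also prove a structure theorem for rational functions, which covers free group algebras.
\end{abstract}
\maketitle

\section{Introduction}
For an operator $a$ in a tracial von Neumann algebra, the Brown measure $\mu_a$ is the probability measure on $\C$ with logarithmic potential $z\mapsto\tau(\log|a-z|)$. Let $s=(s_1,\dots,s_d)$ be a standard free semicircular system, and let $P$ be a non-constant non-commutative polynomial. If $P$ is self-adjoint, the regularity of $\mu_{P(s)}$ is well understood. Shlyakhtenko and Skoufranis \cite{SS} proved that it has no atoms and that its Cauchy transform is algebraic, so it has a piecewise analytic density on $\R$.

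For general $P$, Miyagawa \cite{Miy} showed that the spectrum of $P(s)$ is its $L^2$-spectrum, computed it for several families, and asked whether it always equals the support of $\mu_{P(s)}$. Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite[Theorems 1.1 and 1.3]{CKMYZ} proved that it does. They also proved that the empirical eigenvalue distribution of $P(G_N)$ converges weakly to $\mu_{P(s)}$ almost surely, where $G_N$ is a tuple of independent normalized $N\times N$ GUE matrices. Thus one measure governs both the spectrum and the random matrix model, and it remains to find out what this measure looks like.

Densities are known for particular models, such as $R$-diagonal operators and circular or imaginary semicircular perturbations \cite{HL,BYZ,HH}. Absolute continuity is also known for polynomials in circular operators without adjoints \cite[Theorem A.1]{CKMYZ}. It fails for self-adjoint polynomials, and for less obvious ones: the Brown measure of $s_1(s_2+\frac13)$ has both a planar part and a part on the real line (Example \ref{ex:mixed}). Our main theorem shows that every singular part comes from a single algebraic mechanism, and computes it.

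We give $\C\langle x\rangle=\C\langle x_1,\dots,x_d\rangle$ the involution with $x_j^*=x_j$. A non-constant polynomial is \emph{non-composite} if it is not of the form $p(Q)$ with $p\in\C[t]$ and $\deg p\ge2$. Every non-constant polynomial can be written as $p(Q)$ with $Q$ non-composite. A \emph{metric} for $Q$ is a polynomial $h$ such that
\[ h=h^*\ne0,\qquad hQ=Q^*h. \]
No positivity is required. The \emph{signature} of a self-adjoint operator $b$ is $\sigma(b)=\tau(\sgn b)$. The words ``absolutely continuous'' and ``singular'' refer to area measure.

\begin{thm}\label{Main}
Let $P=p(Q)\in\C\langle x\rangle$ be non-constant, with $Q$ non-composite. The absolutely continuous part of $\mu_{P(s)}$ has a semialgebraic density, and the singular part is as follows.
\begin{enumerate}
\item If no polynomial $\alpha Q+\beta$, with $\alpha\in\C\setminus\{0\}$ and $\beta\in\C$, has a metric, then $\mu_{P(s)}$ is absolutely continuous.
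\item Otherwise, change $p$ and $Q$ affinely so that $Q$ has a metric $h$, and put
\[ \sigma_h(t)=\sigma\bigl(h(s)(Q(s)-t)\bigr),\qquad t\in\R. \]
This function is continuous, and it is analytic and monotone on each interval of the complement of a finite set. The singular part of $\mu_{P(s)}$ is the image under $p$ of the measure
\[ \tfrac12|\sigma_h'(t)|\,dt \]
on $\R$. Its total mass is the maximum of $\sigma(\tilde h(s))$ over all metrics $\tilde h$ for $Q$.
\end{enumerate}
\end{thm}

In particular, the density is real analytic and algebraic on each of finitely many regions bounded by algebraic curves. A singular part is present if and only if we are in case (2) and some metric has non-zero signature. For the spectrum we obtain the following.

\begin{cor}\label{spectrum}
The set $\spec P(s)$ is semialgebraic, and the density in Theorem \ref{Main} is positive almost everywhere on it. In case (1), it is the closure of its interior. It has zero area if and only if some $\alpha Q+\beta$, $\alpha\ne0$, has a metric $h$ with $h(s)\ge0$.
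\end{cor}
\begin{proof}
By \cite[Theorem 1.3]{CKMYZ}, the spectrum is the support of $\mu_{P(s)}$. By Theorem \ref{rational} below, this support is the closure of an open semialgebraic set on which the density is positive, together with the closures of finitely many semialgebraic arcs carrying the singular part. It therefore has zero area exactly when the singular part has mass $1$. Since $h(s)$ has trivial kernel \cite{SS}, we have $\sigma(h(s))=1$ if and only if $h(s)\ge0$.
\end{proof}

The analytic part of the proof works in the skew field $D(s)$ of rational functions in $s$, which is the setting of \cite{Miy}. A function is called \emph{Nash} if it is real analytic and semialgebraic. A \emph{Nash arc} is the image of an open interval under a Nash embedding into $\C$.

\begin{thm}\label{rational}
Let $f\in M_k(D(s))$. Then $\mu_f$ is the sum of a measure with a semialgebraic planar density, measures with semialgebraic densities with respect to length on finitely many Nash arcs, and finitely many atoms. There are no atoms if $k=1$ and $f\notin\C$. Moreover, for every subarc $C$ of these arcs, almost surely,
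\begin{equation}\label{eq:exact}
\liminf_{N\to\infty}\frac{\#\{\text{eigenvalues of }f(G_N)\text{ on }C\}}{kN}\ge\mu_f(C).
\end{equation}
\end{thm}

Eigenvalues are counted with algebraic multiplicity. By \eqref{eq:exact}, mass on a curve is never created in the limit: it is accounted for by eigenvalues that lie exactly on the curve at finite $N$. This has two consequences.

\begin{cor}\label{real}
Let $Q$ be non-composite with a metric $h$. Almost surely, $N^{-1}$ times the counting measure of the real eigenvalues of $Q(G_N)$ converges weakly to $\frac12|\sigma_h'(t)|\,dt$.
\end{cor}
\begin{proof}
By Theorem \ref{Main} and \eqref{eq:exact}, the lower limit of the total masses is at least $\mu_{Q(s)}(\R)$. By \cite[Theorem 1.1]{CKMYZ}, the upper limit of the masses of any closed set $F\subset\R$ is at most $\mu_{Q(s)}(F)$.
\end{proof}

\begin{cor}\label{test}
Let $f$ be a scalar rational expression defined at $s$. If the closure of its set of values at points of $\R^d$ has an interior point in $\C$, then $\mu_{f(s)}$ is absolutely continuous. Likewise, a $*$-polynomial in free Haar unitaries has an absolutely continuous Brown measure whenever its range on the commutative torus has an interior point.
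\end{cor}

Feinberg and Riser \cite{FR} studied the coexistence of real and complex eigenvalues for a GUE matrix multiplied by an indefinite metric, using diagrammatic methods. That a change of signature forces real eigenvalues is classical in indefinite linear algebra \cite{GLR}. The content of our results is that this lower bound is exact, and that there is no other singular mass.

We follow \cite{BSS} in combining linearization with Hermitization. The closest earlier work is \cite{CKMYZ}. It studies the Dyson equation of the irreducible blocks of a pencil, and uses the absence of certain intertwiners to deduce invertibility from harmonicity. Here we compare all the boundary solutions of that equation. If a block is not equivalent to its adjoint, they all give the same gradient of the potential. If it is, the jump of the gradient is the derivative of a signature. Free factorization theory \cite{HKV,Vol} then turns the condition on blocks into the condition on $Q$. We do not attempt such an algebraic classification for rational functions.

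The results of \cite{CKMYZ} are used only in Corollaries \ref{spectrum} and \ref{real}.

\section{Preliminaries}\label{Preliminaries}
We realize $s_j=l_j+l_j^*$ on the full Fock space, where $l_j^*l_k=\delta_{jk}$, and $\tau$ is the vacuum state. On matrices over $L^\infty(s,\tau)$ we write $E=\mathrm{id}\otimes\tau$, and $\tau$ denotes the \emph{unnormalized} trace $\Tr\circ E$. Signatures are taken with this trace. Put $U(a)=\tau(\log|a|)$.

We use the following facts from \cite{Bro,HS}. The affiliated operators with $\tau(\log^+|a|)<\infty$ form an algebra. On it, $U$ is additive under products and over the diagonal blocks of triangular matrices. It is subharmonic along holomorphic families of bounded operators. The Brown measure of a $k\times k$ matrix $a$ is $\frac1{2\pi k}\Delta_zU(a-z)$. If $a$ is bounded and $p\in\C[t]$, then $\mu_{p(a)}=p_*\mu_a$ and $k\int p\,d\mu_a=\tau(p(a))$.

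The signature is unchanged by $b\mapsto c^*bc$ for invertible $c$. It is continuous under convergence in distribution when the limit has trivial kernel. By asymptotic freeness \cite[Section 5.4]{AGZ}, almost surely,
\begin{equation}\label{eq:sign}
N^{-1}\Tr\sgn b(G_N)\longrightarrow\sigma(b(s))
\end{equation}
for all self-adjoint matrices $b$ over $\C\langle x\rangle$ with $\ker b(s)=0$.

We refer to \cite{BCR} for semialgebraic geometry. We use semialgebraic choice and stratification into Nash cells. We also use that pointwise limits in semialgebraic families are semialgebraic, and that a bounded semialgebraic function of one variable has one-sided limits.

\subsection*{Pencils}
A \emph{pencil} of size $n$ is $L=A_0+\sum_{j=1}^dA_jx_j$ with $A_j\in M_n(\C)$. We write $U(L)$ and $\sigma(L)$ for $U(L(s))$ and $\sigma(L(s))$. Sums over $j$ run from $1$ to $d$.

Two pencils are \emph{equivalent} if $L'=CLC'$ with $C,C'\in GL_n(\C)$. A pencil is \emph{full} if no equivalent pencil has an $a\times b$ zero block with $a+b>n$. It is \emph{irreducible} if no equivalent pencil has such a block with $a,b\ge1$ and $a+b\ge n$. Both conditions are Zariski open and invariant under $L\mapsto L^*$. If $L$ is not full, then $L(s)$ has a kernel, by counting dimensions.

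A morphism from $L$ to $L'$ is a pair of scalar matrices $(S,S')$ with $S'L=L'S$. Full pencils are the semistable representations of a Kronecker quiver. They therefore form an abelian category of finite length, whose simple objects are the irreducible pencils \cite{King}. A subobject is a pair $(\mathcal V,\mathcal V')$ of subspaces of equal dimension with $A_j\mathcal V\subset\mathcal V'$ for $0\le j\le d$. Every full pencil is equivalent to a block triangular one with irreducible diagonal blocks, its \emph{composition factors}. By Schur's lemma, the endomorphisms of an irreducible pencil are the pairs $(\lambda,\lambda)$ with $\lambda\in\C$.

We call $L$ \emph{Hermitian} if $L=L^*$, and \emph{self-dual} if it is equivalent to $L^*$.

\begin{lm}\label{selfdual}
If $L$ is irreducible and self-dual, then $CL$ is Hermitian for some $C\in GL_n(\C)$. Equivalent irreducible Hermitian pencils have the same signature up to sign.
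\end{lm}
\begin{proof}
If $L^*=CLC'$, then $L=C'^*CLC'C^*$. By Schur's lemma, $C'^*C=\lambda$ and $C'C^*=\lambda^{-1}$, which forces $|\lambda|=1$. Thus $(CL)^*=\bar\lambda CL$, and we multiply $C$ by a square root of $\bar\lambda$. If $H'$ and $H$ are equivalent and Hermitian, then after a congruence $H'=CH=HC^*$. Schur's lemma shows that $C$ is a real scalar.
\end{proof}

Every $f\in M_k(D(s))$ has a representation $f=bL(s)^{-1}c$ with $L$ full and $b,c$ scalar matrices \cite{MSY}. If $f$ is given by a rational expression, the representation can be chosen to hold wherever the expression is defined \cite{HMS}. For a polynomial we can take $L$ unitriangular. For large $N$, a full pencil is invertible at a generic tuple of $N\times N$ matrices \cite{DM}. Hermitian tuples are Zariski dense, so $f(G_N)=bL(G_N)^{-1}c$ is defined almost surely.

We also need three algebraic results. Here $X$ is a tuple of $N\times N$ matrices.

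\begin{thm}\label{algebra}
Let $Q,Q'\in\C\langle x\rangle$ be non-constant.
\begin{enumerate}
\item \textup{(\cite{HKV})} If $Q$ is irreducible in $\C\langle x\rangle$ and $Q(0)\ne0$, then for all large $N$, $\det Q(X)$ is an irreducible polynomial in the entries of $X$.
\item \textup{(\cite{Vol})} If $Q$ is non-composite, then $Q-z$ is irreducible in $\C\langle x\rangle$ for all but finitely many $z\in\C$.
\item \textup{(\cite{Vol})} If $Q(X)$ and $Q'(X)$ have the same eigenvalues for all $X$ of all sizes, then $Q'a=aQ$ for some non-zero $a\in\C\langle x\rangle$.
\end{enumerate}
\end{thm}

Finally, by Amitsur's theorem \cite[Section 3.2]{Row}, a non-zero polynomial is invertible at a generic $X$ of every large size.

\subsection*{The Dyson equation}
For a tuple $T=(T_1,\dots,T_d)$ of matrices, let $r(T)$ be the spectral radius of $Y\mapsto\sum T_jYT_j^*$. It is unchanged by simultaneous similarity and by taking adjoints. A tuple is \emph{irreducible} if it has no non-trivial common invariant subspace. The next lemma is a standard fact about transfer operators (cf.\ \cite{EH,FNW}).

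\begin{lm}\label{PF}
Suppose that $r(T),r(T')\le1$ and $D=\sum T_jDT_j'^*$ with $D\ne0$. Then $T$ and $T'$ have a common composition factor. If $T=T'$ is irreducible, then all the solutions are multiples of one positive definite matrix.
\end{lm}
\begin{proof}
The map $D\mapsto\sum T_jDT_j'^*$ is block triangular with respect to composition series, so we may assume that both tuples are irreducible. By the Perron--Frobenius theorem \cite{EH}, $\sum T_jYT_j^*=r(T)Y$ for some $Y>0$. After similarities, we thus have $\sum T_jT_j^*\le1$ and $\sum T_j'T_j'^*\le1$. Normalize $\|D\|=1$. For a unit vector $\xi\in\mathcal E=\ker(1-D^*D)$,
\[ 1=\sum\langle DT_j'^*\xi,T_j^*D\xi\rangle\le\Bigl(\sum\|DT_j'^*\xi\|^2\Bigr)^{1/2}\Bigl(\sum\|T_j^*D\xi\|^2\Bigr)^{1/2}\le1. \]
Equality gives $T_j'^*\xi\in\mathcal E$ and $DT_j'^*\xi=T_j^*D\xi$. By irreducibility, $D$ is a unitary intertwiner. If $T=T'$, it is scalar, and undoing the similarity gives a multiple of $Y$.
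\end{proof}

Put $L_T=1+\sum T_j^2+\sum T_jx_j$. Factorizations like the one in the next proof are used in \cite{Leh}. Versions of the determinant formula appear in \cite{Kar,CKMYZ}.

\begin{lm}\label{Fock}
If $r(T)<1$, then $L_T(s)$ is invertible, and
\[ E[L_T(s)^{-1}]=1,\qquad E[s_jL_T(s)^{-1}]=-T_j,\qquad U(L_T)=\tfrac12\Re\sum\Tr T_j^2. \]
\end{lm}
\begin{proof}
We have $L_T(s)=(1+\sum T_j\otimes l_j^*)(1+\sum T_j\otimes l_j)$, and both sums have spectral radius $r(T)^{1/2}$. Applying the two Neumann series to the vacuum gives the first two formulas. They imply $\frac d{dt}U(L_{tT})=t\Re\sum\Tr T_j^2$ on $[0,1]$, which gives the third.
\end{proof}

Let $H=A_0+\sum A_jx_j$ be Hermitian and let $\eta>0$. By \cite{HRS}, $m=E[(H(s)-i\eta)^{-1}]$ is the unique solution with $\Im m>0$ of the Dyson equation
\[ m^{-1}=A_0-i\eta-\sum A_jmA_j. \]
In particular, $m$ is a semialgebraic function of $(H,\eta)$. With $T_j=mA_j$, the equation and its imaginary part read
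\begin{equation}\label{eq:Ward}
m(H-i\eta)=L_T,\qquad \Im m=m\Bigl(\eta+\sum A_j(\Im m)A_j\Bigr)m^*.
\end{equation}
Hence $\sum T_j(\Im m)T_j^*<\Im m$, so $r(T)<1$. Lemma \ref{Fock} now gives
\begin{equation}\label{eq:first}
E[s_j(H(s)-i\eta)^{-1}]=-mA_jm.
\end{equation}

\section{Proof of the structure theorem}\label{structure}
In this section we prove Theorem \ref{rational}. For a pencil $L$ of size $n$, let $\bL=\left(\begin{smallmatrix}0&L\\L^*&0\end{smallmatrix}\right)$, with coefficients $\bA_j$. Write
\[ (\bL(s)-i\eta)^{-1}=\begin{pmatrix}iW&R^*\\R&iV\end{pmatrix},\qquad
\bg(L,\eta)=E[(\bL(s)-i\eta)^{-1}]=\begin{pmatrix}iw&g^*\\g&iv\end{pmatrix}. \]
With $L$ evaluated at $s$, we have $V=\eta(L^*L+\eta^2)^{-1}$, $W=\eta(LL^*+\eta^2)^{-1}$ and $R=(L^*L+\eta^2)^{-1}L^*$. Therefore
\begin{equation}\label{eq:vw}
v,w>0,\qquad \Tr v=\Tr w,\qquad L(s)V=\eta R^*.
\end{equation}
The function $U_\eta(L)=\frac12U(\bL-i\eta)=\frac12\tau\log(L^*L+\eta^2)$ decreases to $U(L)$ as $\eta\downarrow0$. Its derivative in the direction of a pencil $B$ is $\Re\tau(B(s)R)$.

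\begin{lm}\label{bound}
If $L_0$ is irreducible, then $\bg(L,\eta)$ is bounded for $L$ near $L_0$ and $0<\eta\le1$. For every full pencil $L$, we have $U(L)>-\infty$.
\end{lm}
\begin{proof}
Implicit constants depend only on $L_0$. Put
\[ \bv=\Im\bg=\diag(w,v),\qquad \by=\eta+\sum\bA_j\bv\bA_j=\diag(y_1,y_2). \]
By \eqref{eq:Ward}, $O=\bv^{-1/2}\bg\by^{1/2}$ is unitary. The matrices $T_j=\bv^{-1/2}\bg\bA_j\bv^{1/2}$ satisfy $\sum T_jT_j^*<1$, and
\[ \by^{-1/2}(\bL-i\eta)\bv^{1/2}=O^*L_T. \]
Taking the off-diagonal blocks of the coefficients, we obtain
\begin{equation}\label{eq:gauge}
\|y_1^{-1/2}A_jv^{1/2}\|\le d+1,\qquad\|y_2^{-1/2}A_j^*w^{1/2}\|\le d+1\qquad(0\le j\le d).
\end{equation}
By Lemma \ref{Fock}, we also have
\begin{equation}\label{eq:det}
\log\det(\by^{-1/2}\bv^{1/2})=\log|\det\bg|=\tfrac12\Re\sum\Tr T_j^2-2U_\eta(L),
\end{equation}
and the right side is bounded below.

Let $c_1\ge\dots\ge c_n$ and $c_1'\ge\dots\ge c_n'$ be the eigenvalues of $y_1^{-1/2}$ and $v^{1/2}$. Consider subspaces of dimensions $a,b\ge1$ with $a+b\ge n$. By irreducibility and the compactness of Grassmannians, the compression of some $A_j$ between them has norm $\gtrsim1$. Applying this to the leading eigenspaces in \eqref{eq:gauge} gives
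\[ c_ac'_{n+1-a}\lesssim1\quad(1\le a\le n),\qquad c_ac'_{n-a}\lesssim1\quad(1\le a<n). \]
The same holds for $y_2^{-1/2}$ and $w^{1/2}$. The product of all $2n$ quantities of the first kind is $|\det\bg|\gtrsim1$, so each of them is comparable to $1$. The inequalities of the second kind then show that consecutive eigenvalues are comparable. Thus $\|y_1^{-1}\|\|v\|\lesssim1$ and $\|y_2^{-1}\|\|w\|\lesssim1$. Since $\Tr v=\Tr w$, we conclude that $\|\bg\|^2\le\|\bv\|\|\by^{-1}\|\lesssim1$.

Now \eqref{eq:det} shows that $U(L_0)>-\infty$. For a full pencil, we sum over the composition factors.
\end{proof}

We next compare the possible limits of $\bg$. Call an invertible matrix $m$ \emph{admissible} for $L$ if the tuple $mA=(mA_1,\dots,mA_d)$ satisfies
\[ mL=L_{mA},\qquad r(mA)\le1. \]
The first condition says that $m^{-1}=A_0-\sum A_jmA_j$. In that case $m^*$ is admissible for $L^*$, because $(A_jm)_j$ is similar to $mA$.

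\begin{lm}\label{admissible}
Let $m$ and $m'$ be admissible for full pencils $L$ and $L'$.
\begin{enumerate}
\item If $\mathcal V$ is invariant under $mA$, then $(\mathcal V,m^{-1}\mathcal V)$ is a subobject of $L$. In particular, $mA$ is irreducible if $L$ is.
\item If $S(mA)S^{-1}=m'A'$, then $(S,m'^{-1}Sm)$ is an isomorphism from $L$ to $L'$.
\item If $L=L'$, then $D=m-m'$ satisfies $D=\sum mA_jDA_jm'$. Hence either $m=m'$, or $mA$ and $m'^*A^*$ have a common composition factor.
\end{enumerate}
\end{lm}
\begin{proof}
The coefficients of $mL=L_{mA}$ are polynomials in $mA$, which gives (1) and (2). For (3), use $D=m(m'^{-1}-m^{-1})m'$ and Lemma \ref{PF}.
\end{proof}

Let $L$ be irreducible and $\Sigma=\left(\begin{smallmatrix}0&1\\1&0\end{smallmatrix}\right)$. A \emph{boundary value} at $L$ is a limit point of $\bg(L',\eta)\Sigma$ as $(L',\eta)\to(L,0)$. It has the form
\begin{equation}\label{eq:M}
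M=\begin{pmatrix}g^*&iw\\iv&g\end{pmatrix},\qquad v,w\ge0,\quad\Tr v=\Tr w.
\end{equation}
Passing to the limit in the Dyson equation shows that $M$ is admissible for $\hat L=\Sigma\bL=L^*\oplus L$, whose coefficients we denote by $\hat A_j$. A limit of boundary values at pencils converging to $L$ is again a boundary value at $L$.

For a pencil $B=B_0+\sum B_jx_j$ of size $n$, define the $2\times2$ matrix
\[ M[B]=(\mathrm{id}_2\otimes\Tr)\Bigl((1_2\otimes B_0)M-\sum(1_2\otimes B_j)M\hat A_jM\Bigr). \]
By \eqref{eq:first}, along the sequence that defines $M$,
\begin{equation}\label{eq:MB}
\tau(B(s)R)\longrightarrow M[B]_{22},\qquad i\tau(B(s)V)\longrightarrow M[B]_{21}.
\end{equation}

\begin{lm}\label{unique}
If $L$ is irreducible and not self-dual, then $M[B]_{22}$ is the same for all boundary values $M$ at $L$.
\end{lm}
\begin{proof}
The only non-trivial subobjects of $L^*\oplus L$ are its two summands. Its endomorphisms are the pairs $(S,S)$ with $S=\diag(\alpha1_n,\beta1_n)$. If $M\hat A$ is reducible, Lemma \ref{admissible}(1) shows that $v=0$ or $w=0$. By \eqref{eq:M}, both vanish, and $g$ is admissible for $L$.

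Let $M\ne M'$ be boundary values. Conjugation by $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ takes $M'$ to $M'^*$ and $\hat L$ to $\hat L^*$. Hence Lemma \ref{admissible}(3) shows that $M\hat A$ and $M'\hat A$ have a common composition factor.

Suppose that both tuples are reducible. Then $g\ne g'$ are admissible for $L$. By Lemma \ref{admissible}, the irreducible tuples $gA$ and $g'^*A^*$ are similar, and $L$ is self-dual, a contradiction.

So one tuple is irreducible, and the two are similar. Lemma \ref{admissible}(2) gives $M'=SMS^{-1}$ with $S=\diag(\alpha1_n,\beta1_n)$. This conjugation does not change the diagonal entries of $M[B]$.
\end{proof}

Now let $H$ be irreducible and Hermitian. Then $(H(s)-i\eta)^{-1}=R+iV$, so $E[(H(s)-i\eta)^{-1}]$ is bounded by Lemma \ref{bound}. Being semialgebraic, it has a limit $m$ as $\eta\downarrow0$. This limit is admissible for $H$, and $\Im m\ge0$. For a Hermitian pencil $B$, put
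\[ \kappa_H(B)=\Im\Tr\Bigl(B_0m-\sum B_jmA_jm\Bigr)=\lim_{\eta\downarrow0}\Im\tau\bigl(B(s)(H(s)-i\eta)^{-1}\bigr). \]

\begin{lm}\label{circle}
For every boundary value $M$ at $H$ and every Hermitian pencil $B$,
\[ (\Im M[B]_{22})^2+|M[B]_{21}|^2=\kappa_H(B)^2. \]
\end{lm}
\begin{proof}
If $m_1\ne m$ is admissible for $H$, then $m_1A$ is similar to $m^*A$ by Lemma \ref{admissible}(1) and (3). Part (2) and Schur's lemma give $m_1=m^*$. So $m$ and $m^*$ are the only admissible matrices for $H$.

Both $M$ and $1_2\otimes m$ are admissible for $H\oplus H$. By Lemma \ref{admissible}(3), $M\hat A$ has a composition factor of size $n$, so it is reducible. The non-trivial subobjects of $H\oplus H$ have $\mathcal V=\mathcal V'=\xi\otimes\C^n$ with $\xi\in\C^2$. Thus, in a suitable basis of $\C^2$,
\[ M=\begin{pmatrix}m_1&D\\0&m_2\end{pmatrix},\qquad m_1,m_2\in\{m,m^*\},\qquad D=\sum m_1A_jDA_jm_2. \]
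The partial trace $m_1+m_2=g+g^*$ is Hermitian, so $m_2=m_1^*$. By Lemma \ref{PF}, the solutions $D$ lie in the span of one positive definite matrix $Y$.

Suppose first that $m=m^*$. Then $M=1_2\otimes m+Z\otimes Y$ with $Z$ nilpotent. In the original basis, \eqref{eq:M} gives $Z=\left(\begin{smallmatrix}\bar\beta&i\alpha\\i\alpha&\beta\end{smallmatrix}\right)$ with $\alpha\ge0$. Since $\det Z=|\beta|^2+\alpha^2=0$, we have $Z=0$, and both sides of the claim vanish.

Suppose now that $m\ne m^*$. By Lemma \ref{admissible}(3), $m_1-m_1^*$ is a non-zero solution of the equation for $D$. Therefore
\[ M=1_2\otimes\Re m+iZ\otimes\Im m,\qquad \Tr Z=0,\quad Z^2=1. \]
In the original basis, \eqref{eq:M} gives $Z=\left(\begin{smallmatrix}-\beta&\alpha\\\alpha&\beta\end{smallmatrix}\right)$ with $\alpha,\beta$ real and $\alpha^2+\beta^2=1$. With the idempotent $e=(1+Z)/2$, we have $M=e\otimes m+(1-e)\otimes m^*$, and so
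\[ M\hat A_jM=e\otimes mA_jm+(1-e)\otimes(mA_jm)^*. \]
Hence $M[B]$ is a real scalar plus $i\kappa_H(B)Z$, which proves the claim.
\end{proof}

We can now compute the mass of a line.

\begin{lm}\label{line}
Let $K(\zeta)$ be a holomorphic semialgebraic family of irreducible pencils on an open set $\Omega\subset\C$. Then $u(\zeta)=U(K(\zeta))$ is locally Lipschitz, and its gradient agrees almost everywhere with a semialgebraic function. Let $\nu=\frac1{2\pi}\Delta u$, and let $I\subset\Omega\cap\R$ be an open interval.
\begin{enumerate}
\item If $K(t)$ is self-dual for no $t\in I$, then $\nu(I)=0$.
\item If $K(t)$ is Hermitian for all $t\in I$, then $\sigma(K(t))$ is locally Lipschitz with a semialgebraic derivative, and $\nu|_I=\frac12\bigl|\frac d{dt}\sigma(K(t))\bigr|\,dt$.
\end{enumerate}
\end{lm}
\begin{proof}
By Lemma \ref{bound}, $M_\zeta=\lim_{\eta\downarrow0}\bg(K(\zeta),\eta)\Sigma$ exists, and it is semialgebraic and locally bounded in $\zeta$. The functions $U_\eta(K(\zeta))$ are locally Lipschitz, uniformly in $\eta$. By \eqref{eq:MB} and dominated convergence,
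\[ 2\partial_\zeta u=M_\zeta[K'(\zeta)]_{22} \]
as distributions. This proves the first assertion.

Write $\zeta=t+iy$. For $t\in I$, the limits $M_t^\pm=\lim_{y\to\pm0}M_{t+iy}$ exist and are boundary values at $K(t)$. The corresponding limits of $\partial_yu$ are $\gamma_\pm(t)=-\Im M_t^\pm[K'(t)]_{22}$. Test $\Delta u$ against $\phi(t)\psi(y/\varepsilon)$, where $\phi,\psi$ are smooth with compact support and $\psi(0)=1$. Integrating by parts once and letting $\varepsilon\to0$ gives
\[ \nu|_I=\frac{\gamma_+(t)-\gamma_-(t)}{2\pi}\,dt. \]
Part (1) now follows from Lemma \ref{unique}.

In case (2), $K(\bar\zeta)=K(\zeta)^*$ near $I$. So $U_\eta(K(t+iy))$ is even in $y$, and $\gamma_-=-\gamma_+$. For $L=K(\zeta)$, \eqref{eq:vw} gives $\tau(L(s)V)=\eta\Tr g^*\to0$ as $\eta\downarrow0$. Its conjugate $\tau(L(s)^*V)$ also tends to $0$. Hence, for $y\ne0$,
\[ M_\zeta\Bigl[\frac{K(\zeta)-K(\bar\zeta)}{2iy}\Bigr]_{21}=0. \]
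Letting $y\downarrow0$ gives $M_t^+[K'(t)]_{21}=0$. By Lemma \ref{circle}, $|\gamma_+(t)|=|\kappa_{K(t)}(K'(t))|$. Since $\nu\ge0$, its density on $I$ is $\frac1\pi|\kappa_{K(t)}(K'(t))|$.

Finally, $\frac2\pi\tau(\arctan(K(t)(s)/\eta))$ converges to $\sigma(K(t))$ as $\eta\downarrow0$. Its derivative in $t$ is locally bounded, uniformly in $\eta$, and converges to $\frac2\pi\kappa_{K(t)}(K'(t))$. This proves (2).
\end{proof}

\begin{prop}\label{pencils}
Let $L_z$ be a pencil whose coefficients are polynomials in $z$ and which is full for some $z$. Let $\nu=\frac1{2\pi}\Delta_zU(L_z)$. Then $\C$ is the disjoint union of a finite set, finitely many Nash arcs, and an open semialgebraic set on which $\nu$ has a Nash density. On each arc $z=z(t)$, the composition factors of $L_{z(t)}$ can be represented by Nash families $K_1(t),\dots,K_r(t)$ with the following properties.
\begin{enumerate}
\item There is a nowhere vanishing analytic function $\chi$ such that
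\[ \det L_{z(t)}(X)=\chi(t)^N\prod_a\det K_a(t)(X) \]
for all tuples $X$ of $N\times N$ matrices.
\item For $a$ in a set $J$, $K_a(t)$ is Hermitian for all $t$, and $\sigma_a(t)=\sigma(K_a(t))$ has a Nash derivative that vanishes either everywhere or nowhere. For $a\notin J$, $K_a(t)$ is never self-dual.
\item The restriction of $\nu$ to the arc is $\frac12\sum_{a\in J}|\sigma_a'(t)|\,dt$.
\end{enumerate}
We may require that $0$ is in the finite set, and that $\R$ is a union of points of this set and arcs with $z(t)=t$.
\end{prop}
\begin{proof}
Over the algebraic closure of $\C(z)$, the pencil $L_z$ is full. Hence $C(z)L_zC'(z)$ is block triangular with irreducible diagonal blocks, for some invertible matrices $C,C'$ of algebraic functions. Irreducibility is Zariski open. So outside a finite set $F$, all branches of $C$ and $C'$ are holomorphic and invertible, and the specialized blocks are irreducible.

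Cover $\C\setminus F$ by finitely many simply connected open semialgebraic sets, and choose a branch on each. There $U(L_z)$ is a harmonic function plus the sum of the potentials of the blocks. By Lemma \ref{line}, it is locally Lipschitz with a semialgebraic gradient. This gradient is Nash outside a closed semialgebraic set of dimension at most one, which we enlarge to contain $F\cup\R$.

Stratify this set into points and Nash arcs, with each arc inside one member of the cover. Self-duality is a semialgebraic condition. After subdividing, each block is therefore self-dual either everywhere or nowhere on a given arc. In the first case, Lemma \ref{selfdual} and semialgebraic choice make it Hermitian by a left multiplication, which is Nash in $t$ after a further subdivision. This gives (1). Lemma \ref{line} and one more subdivision give (2).

Near each parameter value, all these Nash functions of $t$ extend to holomorphic semialgebraic functions, and $t\mapsto z(t)$ extends conformally. Riesz measures are preserved by conformal changes of variable. So (3) follows from Lemma \ref{line} applied to each block.
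\end{proof}

\begin{proof}[Proof of Theorem \ref{rational}]
Write $f=bL(s)^{-1}c$ and $L_z=\left(\begin{smallmatrix}L&c\\b&z\end{smallmatrix}\right)$. Since $U(L)>-\infty$, we have $\tau(\log^+|f|)<\infty$, and
\[ U(L_z)=U(L)+U(z-f). \]
This is finite for some $z$, so Proposition \ref{pencils} applies with $\nu=k\mu_f$ and gives the decomposition. If $z_0$ is an atom, then $U(L_{z_0})=-\infty$. By Lemma \ref{bound}, $L_{z_0}$ is not full, so $z_0-f$ has a kernel. For $k=1$ this means $f=z_0$, because $D(s)$ is a skew field.

For \eqref{eq:exact}, it suffices to take $C=z([t_1,t_2])$. For large $N$, almost surely,
\[ \det L(G_N)\det(z(t)-f(G_N))=\chi(t)^N\prod_a\det K_a(t)(G_N), \]
and the left side is not identically zero. Since $z'(t)\ne0$, the number of eigenvalues on $C$ is the total number of zeros of the factors in $[t_1,t_2]$, with multiplicity.

For $a\in J$, the matrix $K_a(t)(G_N)$ is Hermitian. Its signature changes only at zeros of its determinant, and by at most twice the nullity. The nullity is at most the order of the zero. So by \eqref{eq:sign}, this factor has at least $\frac N2|\sigma_a(t_2)-\sigma_a(t_1)|-o(N)$ zeros in $[t_1,t_2]$. Each $\sigma_a$ is monotone, so summing over $J$ gives $Nk\mu_f(C)-o(N)$.
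\end{proof}

\begin{proof}[Proof of Corollary \ref{test}]
Use a representation that holds wherever $f$ is defined, and suppose that $\mu_{f(s)}$ is not absolutely continuous. If it has an atom $z_0$, then $L_{z_0}$ is not full, and every scalar value of $f$ is $z_0$.

Otherwise it charges an arc of a curve $\Phi(z,\bar z)=0$, where $\Phi$ is a non-zero polynomial. By \eqref{eq:exact}, for some $N$ the matrix $f(G_N)$ has an eigenvalue on this curve with positive probability. The rational function
\[ X\longmapsto\det\Phi\bigl(f(X)\otimes1,\,1\otimes f(X)^*\bigr) \]
of a Hermitian tuple $X$ then vanishes on a set of positive measure, hence identically. Taking $X=x1_N$ with $x\in\R^d$ shows that all scalar values of $f$ lie on the curve. This proves the first statement.

For the second, we realize free Haar unitaries in $D(s)$. If $c,c'$ are $*$-free circular operators, then $a=cc'^{-1}$ is $R$-diagonal, and the symmetrized law $\tilde\mu$ of $|a|$ is the standard Cauchy law \cite[Theorem 5.2]{HS}. The law of $a+a^*$ is $\tilde\mu\boxplus\tilde\mu$. For bounded $R$-diagonal operators this follows from the cumulants \cite[Lecture 15]{NS}, and in general by truncating $|a|$. So $b=(a+a^*)/2$ is standard Cauchy, and $u=(b-i)(b+i)^{-1}$ is a Haar unitary. The scalar values of this expression are dense in the unit circle. We use four new semicircular operators for each unitary and apply the first statement.
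\end{proof}

\section{Computation of the singular part for polynomials}
In this section $Q$ is non-composite and $Q(0)=0$. On an arc of Proposition \ref{pencils}, call an index $a\in J$ \emph{active} if $\sigma_a$ is not constant. Only active indices contribute to the mass.

\begin{lm}\label{active}
In Proposition \ref{pencils}, suppose that
\[ \det L_z(X)=\pm\det h(X)\det(Q(X)-z) \]
for a non-zero polynomial $h$ and all $X$. Then each arc has at most one active index. If $h=1$ and there is an active index, then $\det(1-Q(X)/z)$ is real for all $z$ on the arc and all Hermitian $X$.
\end{lm}
\begin{proof}
By Theorem \ref{algebra}(1) and (2), there are $N_0$ and uncountably many $t$ such that $\det(Q(X)-z(t))$ is irreducible for every $N\ge N_0$. For all large $N$, \eqref{eq:sign} provides a Hermitian tuple $X_0$ with $\det h(X_0)\ne0$ such that $t\mapsto\det K_a(t)(X_0)$ has a zero for each active $a$. Fix such an $N\ge N_0$.

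For each of these $t$, the polynomial $\det(Q(X)-z(t))$ divides some $\det K_{a_0}(t)(X)$, and all the other factors divide $\det h(X)$. The latter has finitely many divisors up to scalars. Hence there are a fixed $a_0$ and fixed divisors $\delta_a$ of $\det h(X)$ such that
\[ \det K_a(t)(X)=c_a(t)\delta_a(X)\qquad(a\ne a_0) \]
for uncountably many $t$, with scalars $c_a(t)$. By analyticity, this holds for all $t$. Also $c_a(t)\ne0$, since $\det L_{z(t)}(X)$ is not the zero polynomial. Evaluating at $X_0$ shows that no $a\ne a_0$ is active.

If $h=1$ and $a_0$ is active, then the $\delta_a$ are constants. Dividing by the value at $X=0$ gives
\[ \det\bigl(1-Q(X)/z(t)\bigr)=\det K_{a_0}(t)(X)\big/\det K_{a_0}(t)(0), \]
which is real for Hermitian $X$. This holds for all large sizes, and hence for all sizes by adding a zero block to $X$.
\end{proof}

\begin{lm}\label{Theta}
Let $\Theta$ be the set of $t\in\C$ such that $D_X(t)=\det(1-tQ(X))$ is real for all Hermitian tuples $X$ of all sizes. If $\Theta$ is infinite, then it is the union of a line $\theta\R$ and a finite set, and $\theta Q$ has a metric. If $Q$ has a metric, then $\R\subset\Theta$.
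\end{lm}
\begin{proof}
For every large $N$, there is a Hermitian $X$ with $\deg D_X=N$. The index in $\C(t)$ of the field generated by the polynomials $D_X$ thus divides both $N$ and $N+1$. So they generate $\C(t)$. The same holds for the polynomials $\bar D_X(t)=\det(1-tQ^*(X))$. Consider the algebraic set
\[ \mathcal Z=\{(t,t')\in\C^2: D_X(t)=\bar D_X(t')\text{ for all Hermitian }X\}. \]
It contains no horizontal or vertical line, and $\Theta=\{t:(t,\bar t)\in\mathcal Z\}$.

If $\Theta$ is infinite, then $\mathcal Z$ contains an irreducible curve. In its function field we have $\C(t)=\C(t')$, so $t'$ is a M\"obius function of $t$. The defining equations show that $t'$ is finite when $t$ is, so $t'=\alpha t+\beta$. At $t=0$ we obtain $\det(1-\beta Q^*(X))=1$ for all $X$. If $\beta\ne0$, this contradicts Theorem \ref{algebra}(1) for an irreducible factor of $1-\beta Q^*$. Hence $\beta=0$.

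The slope $\alpha$ is unique, because the $\bar D_X$ generate $\C(t)$. So $\Theta$ is the union of $\{t:\bar t=\alpha t\}$ and a finite set. The first set is infinite, so it is a line $\theta\R$.

Put $\tilde Q=\theta Q$. The matrices $\tilde Q(X)$ and $\tilde Q^*(X)$ have the same characteristic polynomial for Hermitian $X$, hence for all $X$. Theorem \ref{algebra}(3) gives $a\ne0$ with $a\tilde Q=\tilde Q^*a$. Then $a^*$ satisfies the same equation, so $a+a^*$ or $i(a-a^*)$ is a metric.

Conversely, let $h$ be a metric for $Q$. For generic Hermitian $X$ of large size, $h(X)$ is invertible, so $Q(X)$ is similar to its adjoint and $D_X$ has real coefficients. Continuity and the addition of zero blocks extend this to all Hermitian $X$.
\end{proof}

The last lemma is a Witt decomposition for pencils.

\begin{lm}\label{Witt}
Let $H$ be a full Hermitian pencil. Let $K_a$, $a\in J$, be Hermitian representatives of its self-dual composition factors, listed with multiplicity. Then $\sigma(H)=\sum_{a\in J}\varepsilon_a\sigma(K_a)$ for some signs $\varepsilon_a$.
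\end{lm}
\begin{proof}
We use induction on the size. Let $(\mathcal V,\mathcal V')$ be a simple subobject, with pencil $K$. Since $H=H^*$, the pair $(\mathcal V'^\perp,\mathcal V^\perp)$ is also a subobject. By simplicity, it either meets the first one trivially or contains it.

In the first case, $\C^n=\mathcal V\oplus\mathcal V'^\perp$, and this sum is orthogonal for all the forms $A_j$. So $H$ is congruent to $H_0\oplus H_1$ with $H_0$ equivalent to $K$, and Lemma \ref{selfdual} applies to $H_0$.

In the second case, with respect to $\mathcal V\oplus(\mathcal V+\mathcal V')^\perp\oplus\mathcal V'$,
\[ H=\begin{pmatrix}0&0&K^*\\0&H_1&*\\K&*&*\end{pmatrix}. \]
Congruence by $\diag(\delta^{-1},1,\delta)$ with $\delta\to0$ removes the starred blocks. The limit is full, so it has trivial kernel at $s$. Since $\left(\begin{smallmatrix}0&K^*\\K&0\end{smallmatrix}\right)$ has signature zero, we get $\sigma(H)=\sigma(H_1)$. If $K$ is self-dual, we choose the signs of the factors $K$ and $K^*$ so that their contributions cancel. In both cases we finish by applying the induction hypothesis to $H_1$.
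\end{proof}

\begin{proof}[Proof of Theorem \ref{Main}]
The density is semialgebraic by Theorem \ref{rational}. We have $\mu_{P(s)}=p_*\mu_{Q(s)}$, and images and preimages of null sets under $p$ are null. So it suffices to find the singular part of $\mu_{Q(s)}$, which has no atoms. We may subtract $Q(0)$. In case (2), comparing the lowest-degree terms of $hQ=Q^*h$ shows that $Q(0)$ is real, so this only translates $t$.

\emph{Step 1: location of the singular part.} Write $Q=bL^{-1}c$ with $L$ unitriangular, and apply Proposition \ref{pencils} to $L_z=\left(\begin{smallmatrix}L&c\\b&z\end{smallmatrix}\right)$. If an arc has positive mass, then $1/z\in\Theta$ along it, by Lemma \ref{active} with $h=1$. By Lemma \ref{Theta}, some non-zero multiple of $Q$ has a metric. This proves (1). If $Q$ itself has a metric, the line in Lemma \ref{Theta} is $\R$. The singular part is then $\mu_{Q(s)}|_\R$.

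\emph{Step 2: its density.} Let $h$ be a metric. Write $\frac12h(Q-z)=b(z)L^{-1}c$, with a new unitriangular pencil $L$ and with $b(z)$ affine in $z$. Put
\[ H_z=\begin{pmatrix}0&b(z)&c^*\\b(\bar z)^*&0&-L^*\\c&-L&0\end{pmatrix}. \]
The Schur complement of the lower right block is $\frac12h(Q-z)+\frac12(Q^*-z)h=h(Q-z)$. That block is invertible at every tuple, with determinant $\pm1$ at matrices, and its potential and signature at $s$ are zero. Hence
\[ \det H_z(X)=\pm\det h(X)\det(Q(X)-z),\qquad U(H_z)=U(h(s))+U(Q(s)-z), \]
and $\sigma(H_t)=\sigma_h(t)$ for real $t$. Non-zero polynomials in $s$ have trivial kernel. So $H_z$ is full, $U(h(s))$ is finite, and $\sigma_h$ is continuous.

Proposition \ref{pencils} now applies to $H_z$ with $\nu=\mu_{Q(s)}$. Consider one of its arcs in $\R$. By Lemma \ref{active}, it has at most one active index.

If there is none, then the arc has no mass. By Lemma \ref{Witt}, $\sigma_h$ takes finitely many values on it, so it is constant.

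If $a$ is active, then the density is $\frac12|\sigma_a'|$. By Lemma \ref{Witt}, $\sigma_h$ agrees at each point with one of finitely many functions $\pm\sigma_a+\text{constant}$. Two distinct such functions meet at most once, since $\sigma_a$ is strictly monotone. By continuity, $\sigma_h$ equals one of them on each of finitely many subintervals.

This proves the stated regularity of $\sigma_h$, and the formula $\mu_{Q(s)}|_\R=\frac12|\sigma_h'(t)|\,dt$.

\emph{Step 3: its mass.} As $t\to\pm\infty$, we have $h(s)(Q(s)-t)/|t|\to\mp h(s)$ in norm, so $\sigma_h(t)\to\mp\sigma(h(s))$. Consequently,
\begin{equation}\label{eq:mass}
\sigma(h(s))=-\frac12\int\sigma_h'(\lambda)\,d\lambda,\qquad
\sigma_h(t)=-\frac12\int\sgn(\lambda-t)\,\sigma_h'(\lambda)\,d\lambda.
\end{equation}
The first identity shows that $\sigma(h(s))\le\mu_{Q(s)}(\R)$ for every metric $h$.

For equality, choose a non-zero real polynomial $q$, whose roots $t_1,\dots,t_m$ are real and simple, such that $q\sigma_h'\le0$ almost everywhere. Then $\tilde h=hq(Q)$ is a metric. Away from the roots, write $\sgn q(\lambda)=c_0+\sum_kc_k\sgn(\lambda-t_k)$. We claim that
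\begin{equation}\label{eq:Hermite}
\sigma(\tilde h(s))=c_0\sigma(h(s))+\sum_kc_k\sigma_h(t_k).
\end{equation}

Evaluate at $G_N$ with $N$ large, so that $h$ and $q(Q)$ are invertible matrices. The generalized eigenspaces of $Q$ for $\lambda$ and $\lambda'$ are orthogonal for the form $h$ unless $\lambda'=\bar\lambda$. A pair of conjugate non-real eigenvalues gives two isotropic subspaces, and contributes zero to the signature of $hq(Q)$. For a real eigenvalue $\lambda$, let $\epsilon_\lambda$ be the signature of $h$ on its generalized eigenspace. There $q(Q)-q(\lambda)$ is nilpotent, so the segment from $hq(Q)$ to $q(\lambda)h$ consists of non-degenerate Hermitian forms. Therefore
\[ \Tr\sgn\bigl(hq(Q)\bigr)=\sum_{\lambda\in\R}\epsilon_\lambda\sgn q(\lambda). \]
The same formula holds with $q$ replaced by $1$ or by $\lambda-t_k$. This gives the matrix version of \eqref{eq:Hermite}, and the claim follows from \eqref{eq:sign}.

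By \eqref{eq:mass} and \eqref{eq:Hermite},
\[ \sigma(\tilde h(s))=-\frac12\int\sgn q(\lambda)\,\sigma_h'(\lambda)\,d\lambda=\frac12\int|\sigma_h'(\lambda)|\,d\lambda=\mu_{Q(s)}(\R).\qedhere \]
\end{proof}

\begin{exam}\label{ex:mixed}
Let $Q=x_1(x_2+\alpha)$ with $\alpha\in\R$. It is non-composite, and $h=x_2+\alpha$ is a metric. If $\alpha=0$, the symmetry $s\mapsto-s$ gives $\sigma_h=0$. So $\mu_{s_1s_2}$ is absolutely continuous, although a metric exists. If $\alpha\ne0$, the real line has mass at least $|\sigma(s_2+\alpha)|>0$.

Put $m_k=\tau((s_2+\alpha)^k)$. Counting non-crossing pairings gives
\[ \tau(Q(s)^2)=m_1^2,\qquad\tau(Q(s)^4)=2m_1^2m_2,\qquad\tau(Q(s)^6)=2m_1^3m_3+3m_1^2m_2^2. \]
If $\alpha\ne0$ and $\mu_{Q(s)}$ is carried by $\R$, the Cauchy--Schwarz inequality gives $2m_1m_3\ge m_2^2$, that is, $\alpha^4+4\alpha^2\ge1$. So for $0<\alpha^2<\sqrt5-2$, both parts of the decomposition are non-zero.
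\end{exam}

\begin{exam}
Corollary \ref{test} applies to every $*$-polynomial in free circular operators whose range on commuting complex variables has an interior point, such as $c^2+c^*$ or $c_1c_2^*+c_2c_1c_1^*$. It also applies to $u_1+u_2+u_1u_2u_1^{-1}u_2^{-1}$ in free Haar unitaries.

It does not apply to $Q=x_1+[x_1,x_2]$, whose scalar values are real, but Theorem \ref{Main} does. This polynomial is non-composite. If $\alpha Q+\beta$ had a metric, its characteristic polynomials at Hermitian tuples would be real. Size one then forces $\alpha,\beta\in\R$, so $\Tr Q(X)^3$ would be real for all Hermitian $X$. Its part of degree six is $\Tr[X_1,X_2]^3$, which is purely imaginary, and non-zero for suitable $3\times3$ matrices. Hence $\mu_{Q(s)}$ is absolutely continuous, and $\spec Q(s)$ is the closure of its interior.
\end{exam}

\end{document}
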